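\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}^{2}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title[Trudinger-Moser-Onofri inequalities for Landau levels]{Sharp Trudinger-Moser-Onofri inequalities for Landau levels and the Szeg\H{o} inequalities on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp, conformally invariant Trudinger-Moser-Onofri inequality for any number of filled Landau levels of a magnetic monopole on $\Sp$, and we find all its extremals. It bounds the determinant of the compression of $e^{u}$ to these levels in terms of the Dirichlet energy of $u$. For zero field it gives the full sequence of Szeg\H{o} inequalities on $\Sp$, one for the spherical harmonics of degree at most $n$ for each $n$. The case $n=0$ is Onofri's inequality. The proof identifies the determinant with the minimum of Donaldson's functional on an extension of vector bundles, and then estimates this minimum by a Toda functional. In the limit of large flux we obtain the sharp inequality for a constant magnetic field in $\R^{2}$.
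\end{abstract}

\maketitle

\section{Introduction}

The Trudinger-Moser inequality \cite{mo} on the unit sphere $\Sp\subset\R^{3}$, in the sharp logarithmic form due to Onofri \cite{on}, states that for each real-valued $u\in H^{1}(\Sp)$,
\begin{equation}\label{onofri}
\log\int_{\Sp}e^{u}d\omega\leq \int_{\Sp}u\,d\omega+\frac14\int_{\Sp}|\nabla u|^{2}d\omega .
\end{equation}
Here $d\omega$ is the area measure normalized to have mass one, and the constant $\frac14$ corresponds to Moser's exponent $4\pi$.

Lu and Yang \cite{ly} studied the effect of a magnetic field on such inequalities. For the Aharonov-Bohm field they proved a Trudinger-Moser inequality with the Hardy weight $|x|^{-2}$, and they showed that the sharp exponent is still $4\pi$. Their inequality concerns a single wave function. In this paper we consider uniform magnetic fields and replace the single function by a whole spectral subspace. The sharp constant then depends on the flux and on the number of energy levels, and we determine it in all cases.

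The model for such a result is on the circle. If $P_{n}$ is the projection onto the span of $1,e^{i\theta},\dots,e^{in\theta}$, then
\begin{equation}\label{szego}
\log\det(P_{n}e^{u}P_{n})\leq (n+1)\widehat{u}(0)+\sum_{k\geq1}k|\widehat{u}(k)|^{2},\qquad n=0,1,2,\dots
\end{equation}
These are the Szeg\H{o} inequalities; see \cite{grs,wi}. The first of them is the Lebedev-Milin inequality, which is the one-dimensional form of \eqref{onofri}.

On $\Sp$ the natural $P_{n}$ is the projection onto the spherical harmonics of degree at most $n$. Okikiolu \cite{ok} proved the strong Szeg\H{o} limit theorem for the resulting determinants. The problem of extending the sequence \eqref{szego} to $\Sp$ was taken up by Chang and Hang \cite{ch}, who improved \eqref{onofri} under moment constraints, and by Chang and Gui \cite{cg}, who found a sharp counterpart of the second inequality:
\begin{equation}\label{changgui}
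\log\Big[\Big(\int_{\Sp}e^{u}d\omega\Big)^{2}-\Big|\int_{\Sp}xe^{u}d\omega\Big|^{2}\Big]\leq 2\int_{\Sp}u\,d\omega+\frac13\int_{\Sp}|\nabla u|^{2}d\omega .
\end{equation}

Magnetic fields place these questions in one family. Let $z=y_{1}+iy_{2}$ be the stereographic coordinate. For integers $p,q\geq0$, set
\begin{equation*}
V_{p,q}=\operatorname{span}\Big\{\frac{z^{j}\bar z^{k}}{(1+|z|^{2})^{(p+q)/2}}:\ 0\leq j\leq p,\ 0\leq k\leq q\Big\}\subset L^{2}(\Sp),
\end{equation*}
and denote by $P_{p,q}$ the orthogonal projection onto $V_{p,q}$. The potential
\begin{equation*}
\mathbf{A}=\frac{p-q}{1+|y|^{2}}(y_{2},-y_{1})
\end{equation*}
describes a monopole with $|p-q|$ flux quanta. The space $V_{p,q}$ is the sum of the lowest $\min(p,q)+1$ eigenspaces, or Landau levels, of the corresponding magnetic Laplacian on $\Sp$ (see \cite{wy}). In particular, $V_{n,n}$ is the space of spherical harmonics of degree at most $n$. All determinants $\det(P_{p,q}e^{u}P_{p,q})$ are taken on $V_{p,q}$.

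The lowest Landau level $V_{p,0}$ consists of holomorphic sections. Its determinant was studied by Gillet and Soul\'e \cite{gs} and by Fang \cite{fa}, and the sharp result is the following.

\begin{theorem}[Berman \cite{be}]\label{thberman}
Let $p\geq0$. For each real-valued $u\in H^{1}(\Sp)$,
\begin{equation*}
\log\det(P_{p,0}e^{u}P_{p,0})\leq (p+1)\Big(\int_{\Sp}u\,d\omega+\frac{1}{2(p+2)}\int_{\Sp}|\nabla u|^{2}d\omega\Big).
\end{equation*}
\end{theorem}

The cases $p=0$ and $p=1$ are \eqref{onofri} and \eqref{changgui}. See \cite{be2} for applications to the Coulomb gas and \cite{ls} for holomorphic Gram determinants on the CR sphere. Berman's proof uses the convexity of the determinant along geodesics of K\"ahler metrics, and this depends on the sections being holomorphic. It does not apply to higher Landau levels or to spherical harmonics.

Our main result covers every flux and every number of levels.

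\begin{theorem}\label{thmain}
Let $p,q\geq0$. For each real-valued $u\in H^{1}(\Sp)$,
\begin{equation}\label{main}
\frac{\log\det(P_{p,q}e^{u}P_{p,q})}{(p+1)(q+1)}\leq \int_{\Sp}u\,d\omega+\frac{1}{2(p+q+2)}\int_{\Sp}|\nabla u|^{2}d\omega .
\end{equation}
Equality holds if and only if $u(x)=c-(p+q+2)\log(1+\xi\cdot x)$ for some $c\in\R$ and $\xi\in\R^{3}$ with $|\xi|<1$. In particular, the constant $\frac{1}{2(p+q+2)}$ is sharp.
\end{theorem}

\begin{remark}
The determinant in \eqref{main} is the expectation of $\exp\sum_{j}u(x_{j})$, where the $x_{j}$ are the positions of $(p+1)(q+1)$ fermions filling $V_{p,q}$; see \eqref{andreief}. Suppose that $u$ has mean zero and that its Dirichlet integral with respect to the usual area is one. Applying \eqref{main} to the multiples of $u$ and using Markov's inequality, we get
\begin{equation*}
\operatorname{Prob}\Big(\Big|\sum_{j}u(x_{j})\Big|>t\Big)\leq 2e^{-\beta_{p,q}t^{2}},\qquad \beta_{p,q}=\frac{2\pi}{p+1}+\frac{2\pi}{q+1}.
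\end{equation*}
Thus $\beta_{p,q}$ takes the place of Moser's exponent $\beta_{0,0}=4\pi$.
\end{remark}

Taking $p=q=n$, we obtain the Szeg\H{o} inequalities on the sphere.

\begin{corollary}\label{coszego}
Let $P_{n}$ be the projection onto the spherical harmonics of degree at most $n$. For each $n\geq0$ and each real-valued $u\in H^{1}(\Sp)$,
\begin{equation*}
\log\det(P_{n}e^{u}P_{n})\leq (n+1)^{2}\int_{\Sp}u\,d\omega+\frac{n+1}{4}\int_{\Sp}|\nabla u|^{2}d\omega .
\end{equation*}
Equality holds if and only if $u(x)=c-2(n+1)\log(1+\xi\cdot x)$ with $|\xi|<1$.
\end{corollary}

Letting the flux tend to infinity gives an inequality for a constant magnetic field in the plane.

\begin{theorem}\label{thplane}
Let $B>0$, $\mathbf{A}=\frac{B}{2}(x_{2},-x_{1})$ and $r\geq1$. Let $\Pi$ be the projection onto the lowest $r$ Landau levels of $-(\nabla+i\mathbf{A})^{2}$ in $L^{2}(\R^{2})$. For each real-valued $u\in C_{0}^{\infty}(\R^{2})$,
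\begin{equation*}
\log\det\big(I+\Pi(e^{u}-1)\Pi\big)\leq \frac{rB}{2\pi}\int_{\R^{2}}u\,dx+\frac{r}{8\pi}\int_{\R^{2}}|\nabla u|^{2}dx ,
\end{equation*}
and the constant $\frac{r}{8\pi}$ cannot be lowered.
\end{theorem}

To prove Theorem \ref{thmain}, we associate with a weight $g$ a holomorphic vector bundle of rank $p+q+2$ on $\Sp$. We show that $2\log\det(P_{p,q}gP_{p,q})$ is, up to a constant, the minimum of Donaldson's functional \cite{do} on this bundle. This identity is modeled on Quillen's theorem on determinants of Cauchy-Riemann operators \cite{qu}, but we prove it directly. Every Hermitian metric on the bundle then gives an upper bound for the determinant. Metrics adapted to osculating flags give a Toda functional, which we estimate with the inequality of Gui and Moradifam \cite{gm}. We also borrow the entropy duality of Carlen and Loss \cite{cl} and the balancing argument of Bourguignon, Li and Yau \cite{bly}.

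Section 2 collects the tools and reduces Theorem \ref{thmain} to a dual inequality. Section 3 proves the bound of Toda type. Theorem \ref{thmain} is proved in Section 4 for $p=q$ and in Section 5 for $p\neq q$. Section 6 contains the proof of Theorem \ref{thplane}.

\section{Notations and preliminaries}

Complex conjugation interchanges $V_{p,q}$ and $V_{q,p}$, so we assume $p\geq q$. We set
\begin{equation*}
N=p+1,\qquad r=q+1,\qquad s=N+r,\qquad d_{k}=k(s-k)\quad(0\leq k\leq s).
\end{equation*}
Thus $\dim V_{p,q}=Nr=d_{r}$. We write $\int f$ for $\int_{\Sp}f\,d\omega$ and $dA$ for Lebesgue measure on $\C$, so that $d\omega=\pi^{-1}(1+|z|^{2})^{-2}dA$. A \emph{density} is a smooth positive function $\nu$ on $\Sp$ with $\int\nu=1$, and $\Ent(\nu)=\int\nu\log\nu$.

Let $\Delta$ be the Laplace-Beltrami operator. For a function $u$ and for functions $f,h$ of mean zero, all real, put
\begin{equation*}
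D(u)=\frac12\int|\nabla u|^{2},\qquad \langle f,h\rangle=\frac12\int f(-\Delta)^{-1}h,\qquad \|f\|^{2}=\langle f,f\rangle .
\end{equation*}
For $t>0$ we have
\begin{equation}\label{young}
\int fu\leq t\|f\|^{2}+\frac1tD(u),\quad\text{with equality if and only if }-\Delta u=tf.
\end{equation}

\subsection{Conformal maps}
For $\gamma(z)=\frac{az+b}{cz+d}$ with $ad-bc=1$, set
\begin{equation*}
\ell_{\gamma}=\frac{|az+b|^{2}+|cz+d|^{2}}{1+|z|^{2}} .
\end{equation*}
Then $\gamma^{*}d\omega=\ell_{\gamma}^{-2}d\omega$ and $\ell_{\gamma'\circ\gamma}=(\ell_{\gamma'}\circ\gamma)\ell_{\gamma}$. These functions form the set
\begin{equation*}
\mathcal{L}=\{\cosh\tau+(\xi\cdot x)\sinh\tau:\ \tau\geq0,\ \xi\in\Sp\}.
\end{equation*}
A direct calculation gives, for $\ell\in\mathcal{L}$,
\begin{equation}\label{ell}
\Delta\log\ell=\ell^{-2}-1,\qquad D(\log\ell)=\int\log\ell .
\end{equation}
It follows that $J_{t}(u)=\int u+\frac1tD(u)$ satisfies
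\begin{equation}\label{Jinv}
J_{t}(u\circ\gamma-t\log\ell_{\gamma})=J_{t}(u),\qquad t>0,
\end{equation}
and that for every density $\nu$,
\begin{equation}\label{logell}
\int\nu\log\ell=\|y\|^{2}-2\langle\nu-1,y\rangle,\qquad\text{where } y=\ell^{-2}-1 .
\end{equation}

We call $\nu$ \emph{centered} if $\int\nu\log\ell\geq0$ for all $\ell\in\mathcal{L}$. Since $\ell\geq\frac12e^{\tau}(1+\xi\cdot x)$, the function $\ell\mapsto\int\nu\log\ell$ attains its minimum at some $\ell_{\gamma}$. By the formula for $\ell_{\gamma'\circ\gamma}$, the push-forward of $\nu\,d\omega$ by $\gamma$ has a centered density.

\subsection{The dual inequality}
Write $T(g)=T_{p,q}(g)=\det(P_{p,q}gP_{p,q})$. If $F_{1},\dots,F_{d_{r}}$ is an orthonormal basis of $V_{p,q}$, then
\begin{equation}\label{andreief}
T(g)=\frac{1}{d_{r}!}\int_{(\Sp)^{d_{r}}}|\det(F_{j}(x_{k}))|^{2}\prod_{k}g(x_{k})\,d\omega(x_{k}).
\end{equation}
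Hence $u\mapsto d_{r}^{-1}\log T(e^{u})$ is convex. If $g=e^{u}$ is smooth, its differential at $u$ is the density
\begin{equation*}
\nu[g]=\frac{g}{d_{r}}\sum_{j}|F_{j}^{g}|^{2},
\end{equation*}
where $(F_{j}^{g})$ is an orthonormal basis of $V_{p,q}$ in $L^{2}(g\,d\omega)$. For a density $\nu$, define
\begin{equation}\label{Lambda}
\Lambda(\nu)=\Lambda_{p,q}(\nu)=\inf_{g}\Big(\frac{1}{d_{r}}\log T(g)-\int\nu\log g\Big),
\end{equation}
the infimum being over smooth positive $g$. By convexity,
\begin{equation}\label{attain}
\text{the infimum in \eqref{Lambda} is attained at $g$ whenever }\nu[g]=\nu .
\end{equation}

\begin{lemma}\label{lmreduce}
Suppose that every centered density $\nu$ satisfies
\begin{equation}\label{dual}
\Lambda(\nu)\leq-s\|\nu-1\|^{2},\quad\text{with equality only if }\nu=1 .
\end{equation}
Then Theorem \ref{thmain} holds for the pair $(p,q)$.
\end{lemma}

\begin{proof}
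Inequality \eqref{main} says that $d_{r}^{-1}\log T(e^{u})\leq J_{s}(u)$. The map $F\mapsto(cz+d)^{p}\overline{(cz+d)}^{\,q}F\circ\gamma$ preserves the polynomials of degree at most $p$ in $z$ and at most $q$ in $\bar z$. It has determinant one, because $SL_{2}(\C)$ has no nontrivial characters. A change of variables in the Gram matrix therefore gives
\begin{equation*}
T\big((g\circ\gamma)\ell_{\gamma}^{-s}\big)=T(g),\qquad \nu\big[(g\circ\gamma)\ell_{\gamma}^{-s}\big]d\omega=\gamma^{*}\big(\nu[g]d\omega\big).
\end{equation*}
Together with \eqref{Jinv}, this shows that both sides of \eqref{main} are invariant under $u\mapsto u\circ\gamma-s\log\ell_{\gamma}$. In particular the functions $c-s\log\ell$, $\ell\in\mathcal{L}$, give equality. These are the functions listed in the theorem.

Let $u$ be smooth. By the invariance we may assume that $\nu=\nu[e^{u}]$ is centered. By \eqref{attain}, \eqref{dual} and \eqref{young},
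\begin{equation*}
\frac{1}{d_{r}}\log T(e^{u})=\Lambda(\nu)+\int\nu u\leq\int u+\int(\nu-1)u-s\|\nu-1\|^{2}\leq J_{s}(u).
\end{equation*}
Equality forces $\nu=1$ and $-\Delta u=s(\nu-1)=0$, so $u$ is constant.

The map $u\mapsto e^{u}$ is continuous from $H^{1}$ to each $L^{m}$, $m<\infty$. Hence \eqref{main} extends to $H^{1}$ by density. An extremal in $H^{1}$ solves $-\Delta u=s(\Phi e^{u}-1)$ with $\Phi$ smooth. It is therefore smooth, and the preceding paragraph applies to it.
\end{proof}

\subsection{The Gui-Moradifam inequality}
Gui and Moradifam \cite{gm} proved the following statement, which had been conjectured by Chang and Yang: for $v\in H^{1}(\Sp)$,
\begin{equation}\label{GM}
\log\int e^{v}\leq\int v+\frac18\int|\nabla v|^{2}=J_{4}(v)\qquad\text{if }\int xe^{v}=0 .
\end{equation}
We use it in a dual form which has no constraint.

\begin{lemma}\label{lmGM}
For every density $\nu$ there is $\ell\in\mathcal{L}$ such that
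\begin{equation*}
\Ent(\nu)\geq4\|\nu-1\|^{2}+2\int\nu\log\ell .
\end{equation*}
In particular, $\Ent(\nu)\geq4\|\nu-1\|^{2}$ if $\nu$ is centered.
\end{lemma}

\begin{proof}
Solve $-\Delta u=4(\nu-1)$, and let $\ell=\ell_{\gamma}$ minimize $\int e^{u}\ell^{2}$ over $\mathcal{L}$. Define $v$ by $u=v\circ\gamma-4\log\ell_{\gamma}$. Then $\int e^{u}\ell_{\gamma'\circ\gamma}^{2}=\int e^{v}\ell_{\gamma'}^{2}$ for all $\gamma'$. The right side is thus minimal at $\ell_{\gamma'}=1$, which gives $\int xe^{v}=0$. By \eqref{GM} and \eqref{Jinv},
\begin{equation*}
\log\int e^{u}\ell^{2}=\log\int e^{v}\leq J_{4}(v)=J_{4}(u).
\end{equation*}
Jensen's inequality and the equality case of \eqref{young} now yield
\begin{equation*}
\Ent(\nu)\geq\int\nu(u+2\log\ell)-J_{4}(u)=4\|\nu-1\|^{2}+2\int\nu\log\ell .\qedhere
\end{equation*}
\end{proof}

\subsection{Donaldson's functional}
Let $E$ be a holomorphic vector bundle on $\Sp$. A Hermitian metric is written $|v|^{2}=v^{*}Hv$ in a holomorphic frame, and its normalized curvature is $\Theta(H)=\frac{i}{2\pi}\bar\partial(H^{-1}\partial H)$. We trivialize the line bundle $\cO(k)$ over $\C$ as usual. Its standard metric $(1+|z|^{2})^{-k}$ has curvature $k\,d\omega$. Donaldson's functional is
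\begin{equation*}
M_{E}(H_{1},H_{0})=\int_{0}^{1}\int_{\Sp}\tr\big(H_{t}^{-1}\dot H_{t}\,\Theta(H_{t})\big)dt,
\end{equation*}
where $H_{t}$ is a smooth path of metrics from $H_{0}$ to $H_{1}$. We need the following facts; see \cite[Section 1]{do} and \cite[Chapter VI]{ko}.

\begin{itemize}
\item $M_{E}$ does not depend on the path. For a line bundle,
\begin{equation}\label{Mline}
M_{E}(e^{\varphi}H,H)=D(\varphi)+\int_{\Sp}\varphi\,\Theta(H).
\end{equation}
\item For each $H_{0}$, a flat metric on $E$ minimizes $M_{E}(\cdot,H_{0})$.
\item Let $0\to S\xrightarrow{\iota}E\xrightarrow{\rho}Q\to0$ be a holomorphic exact sequence. A metric $H$ on $E$ induces metrics $H_{S},H_{Q}$ and an orthogonal lift $\lambda:Q\to E$ of $\rho$. Define $b_{H}:Q\to S$ by $\partial_{\bar z}\lambda=\iota b_{H}$. Let $b_{H}^{\dagger}=H_{Q}^{-1}b_{H}^{*}H_{S}$ be its adjoint, and put
\begin{equation*}
\mathcal{B}(H)=\frac1\pi\int_{\C}\tr(b_{H}^{\dagger}b_{H})\,dA .
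\end{equation*}
Then
\begin{equation}\label{Mexact}
M_{E}(H,H')=M_{S}(H_{S},H'_{S})+M_{Q}(H_{Q},H'_{Q})+\mathcal{B}(H)-\mathcal{B}(H').
\end{equation}
\end{itemize}

\subsection{Osculating flags}\label{ssflag}
Let $e_{k}(z)\in\C^{k+1}$ be the column vector with entries $\binom{k}{j}^{1/2}z^{j}$, $0\leq j\leq k$. Then $|e_{k}|^{2}=(1+|z|^{2})^{k}$.

Fix a constant metric on $\C^{m}$ and a curve $e=Xe_{m-1}$ with $X\in GL_{m}(\C)$. The spaces $E_{j}=\operatorname{span}(e,e',\dots,e^{(j-1)})$ extend to holomorphic subbundles of $\Sp\times\C^{m}$ of degree $-j(m-j)$. Let $L_{j}$ be the orthogonal complement of $E_{j-1}$ in $E_{j}$. We recall the Pl\"ucker formulas \cite[Chapter 2, Section 4]{gh}. Since $\partial_{z}E_{j}\subset E_{j+1}$, the only off-diagonal components of $\partial_{\bar z}$ in the splitting $\bigoplus L_{j}$ are maps $b_{j}:L_{j+1}\to L_{j}$. They satisfy
\begin{equation*}
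\frac1\pi|b_{j}|^{2}dA=-\Theta(\det E_{j})=j(m-j)\sigma_{j}\,d\omega,\qquad1\leq j\leq m-1,
\end{equation*}
with densities $\sigma_{j}$. Moreover, for $m\geq2$,
\begin{equation}\label{plucker}
\Delta\log\sigma_{1}=2-2(m-1)\sigma_{1}+2(m-2)\sigma_{2},
\end{equation}
where the last term is absent if $m=2$.

Let $H$ be the product metric on $\cO(k)\otimes\C^{m}$, and let $H_{\varphi}$ be obtained by multiplying $H$ by $e^{\varphi_{j}}$ on $\cO(k)\otimes L_{j}$ for each $j$. Repeated use of \eqref{Mexact}, followed by \eqref{Mline}, gives
\begin{equation}\label{Mflag}
\begin{split}
M(H_{\varphi},H)={}&\sum_{j=1}^{m}\Big(D(\varphi_{j})+k\int\varphi_{j}\Big)\\
&+\sum_{j=1}^{m-1}j(m-j)\int\sigma_{j}\big(e^{\varphi_{j}-\varphi_{j+1}}-1-(\varphi_{j}-\varphi_{j+1})\big).
\end{split}
\end{equation}

\section{A bound of Toda type for the determinant}

Let
\begin{equation*}
S=\cO(-N)\otimes\C^{r},\qquad Q=\cO(r)\otimes\C^{N},
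\end{equation*}
and let $H_{S}^{0},H_{Q}^{0}$ be their standard metrics. For a smooth function $g$ on $\Sp$, define the $r\times N$ matrix
\begin{equation*}
b_{g}=\frac{g}{(1+|z|^{2})^{s}}\,\overline{e_{q}}\,e_{p}^{*}.
\end{equation*}
The entries of $(1+|z|^{2})^{-k}\overline{e_{k}}$ are smooth sections of $\cO(-k)$, and $(1+|z|^{2})^{-2}d\bar z$ is a smooth $(0,1)$-form with values in $\cO(-2)$. Since $s=p+q+2$, the form $b_{g}\,d\bar z$ is smooth on $\Sp$ with values in $\operatorname{Hom}(Q,S)$. Let $E_{g}$ be the bundle $S\oplus Q$ with the holomorphic structure
\begin{equation*}
\bar\partial_{g}=\begin{pmatrix}\bar\partial& b_{g}\,d\bar z\\0&\bar\partial\end{pmatrix}.
\end{equation*}
It has rank $s$ and degree zero, and $0\to S\to E_{g}\to Q\to0$ is exact. For a metric $H$ on $E_{g}$, set
\begin{equation*}
\mathcal{A}_{g}(H)=M_{S}(H_{S},H_{S}^{0})+M_{Q}(H_{Q},H_{Q}^{0})+\mathcal{B}(H),\qquad W(g)=\inf_{H}\mathcal{A}_{g}(H).
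\end{equation*}
By \eqref{Mexact}, $\mathcal{A}_{g}$ differs from Donaldson's functional of $E_{g}$ by a constant. Hence any flat metric minimizes it.

\begin{lemma}\label{lmW}
If $g$ is smooth and positive, then $E_{g}$ is holomorphically trivial and
\begin{equation*}
W(g)=W(1)+2\log T(g).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\mathcal{U}$ be the space of $\C^{N}$-valued polynomials in $z$ of degree at most $q$. Let $\mathcal{V}$ be the space of $\C^{r}$-valued polynomials in $z$ of degree at most $p$. For a smooth function $h$, define $\Gamma_{h}:\mathcal{U}\to\mathcal{V}^{*}$ by
\begin{equation*}
(\Gamma_{h}a)(\alpha)=\frac1\pi\int_{\C}\alpha^{T}b_{h}a\,dA=\int h\,\frac{(\alpha^{T}\overline{e_{q}})\,\overline{(e_{p}^{T}\bar a)}}{(1+|z|^{2})^{p+q}} .
\end{equation*}
Each of $\alpha\mapsto\alpha^{T}\overline{e_{q}}$ and $a\mapsto e_{p}^{T}\bar a$ is a bijection onto the polynomials of degree at most $p$ in $z$ and at most $q$ in $\bar z$. So in suitable bases, independent of $h$, the matrix of $\Gamma_{h}$ is the Gram matrix with weight $h$ of an orthonormal basis of $V_{p,q}$. In these bases $\det\Gamma_{h}=T(h)$. In particular $\Gamma_{g}$ is invertible.

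A holomorphic section of $E_{g}\otimes\cO(-1)$ is a pair $(\phi,a)$, where $a\in\mathcal{U}$, $\phi$ is a smooth section of $\cO(-N-1)\otimes\C^{r}$, and $\partial_{\bar z}\phi=-b_{g}a$. For $\alpha\in\mathcal{V}$, the form $\alpha^{T}\phi\,dz$ is smooth on $\Sp$, so Stokes' theorem gives $\Gamma_{g}a=0$. Thus $a=0$, and then $\phi=0$. By Grothendieck's theorem, $E_{g}$ is a sum of line bundles. We have just shown that their degrees are nonpositive, and they add up to zero. Hence $E_{g}$ is trivial.

Now let $g_{t}=1-t+tg$, $0\leq t\leq1$. The kernels of the elliptic operators $\bar\partial_{g_{t}}$ have constant dimension $s$, so they have bases depending smoothly on $t$. Declaring these frames orthonormal, we get a smooth family $H_{t}$ of flat metrics, and $W(g_{t})=\mathcal{A}_{g_{t}}(H_{t})$. For a fixed metric $H$ on $S\oplus Q$, the quantities $H_{S}$, $H_{Q}$ and $b_{H}-b_{g_{t}}$ do not depend on $t$. Since $H_{t}$ is a critical point of $\mathcal{A}_{g_{t}}$, we obtain, with $\dot g=g-1$,
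\begin{equation}\label{dW}
\frac{d}{dt}W(g_{t})=\frac2\pi\operatorname{Re}\int_{\C}\tr(b_{H_{t}}^{\dagger}b_{\dot g})\,dA .
\end{equation}

Fix $t$, write $H=H_{t}$, and identify $E_{g_{t}}$ with $\Sp\times\C^{s}$ by the orthonormal holomorphic frame. The maps $\iota$ and $\rho$ become polynomial matrices of degrees at most $N$ and $r$ respectively, and $\rho(z)\iota(z)=0$. Therefore
\begin{equation*}
K(z,w)=\frac{\rho(z)\iota(w)}{z-w}
\end{equation*}
is an $N\times r$ polynomial matrix of degree at most $q$ in $z$ and at most $p$ in $w$. On the diagonal, $K(z,z)=-\rho\iota'$.

The orthogonal lift $\lambda$ satisfies $\lambda^{*}\iota=0$ and $\lambda^{*}=H_{Q}\rho$. Applying $\partial_{z}$ to the first identity gives $b_{H}^{*}H_{S}+H_{Q}\rho\iota'=0$. This means that
\begin{equation}\label{bK}
b_{H}^{\dagger}(z)=K(z,z).
\end{equation}

Next define $R_{h}:\mathcal{U}\to\mathcal{U}$ by
\begin{equation*}
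R_{h}a(z)=\frac1\pi\int_{\C}K(z,w)b_{h}(w)a(w)\,dA(w).
\end{equation*}
Because $K$ has degree at most $p$ in $w$, we have $R_{h}=Y\Gamma_{h}$ with a linear map $Y:\mathcal{V}^{*}\to\mathcal{U}$ independent of $h$. We claim that $R_{g_{t}}$ is the identity. Let $\lambda_{0}$ be the inclusion of $Q$ in $S\oplus Q$, written in our frame. Then
\begin{equation*}
\rho\lambda_{0}=I,\qquad\partial_{\bar w}\lambda_{0}=\iota b_{g_{t}},\qquad\lambda_{0}(w)=O(|w|^{-r})\ \text{ as }w\to\infty .
\end{equation*}
For $a\in\mathcal{U}$ the function $\lambda_{0}a$ tends to zero at infinity. The Cauchy-Pompeiu formula gives
\begin{equation*}
R_{g_{t}}a(z)=\frac{\rho(z)}{\pi}\int_{\C}\frac{\partial_{\bar w}(\lambda_{0}a)(w)}{z-w}\,dA(w)=\rho(z)\lambda_{0}(z)a(z)=a(z),
\end{equation*}
as claimed. Hence $Y=\Gamma_{g_{t}}^{-1}$, and
\begin{equation*}
\frac{d}{dt}\log T(g_{t})=\tr(\Gamma_{g_{t}}^{-1}\Gamma_{\dot g})=\tr R_{\dot g}=\frac1\pi\int_{\C}\tr\big(K(w,w)b_{\dot g}(w)\big)dA(w).
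\end{equation*}
The last equality follows by computing the trace in the monomial basis of $\mathcal{U}$. Comparing with \eqref{dW} and \eqref{bK}, we see that $W(g_{t})-2\log T(g_{t})$ is constant in $t$. Since $T(1)=1$, the lemma follows.
\end{proof}

We now construct test metrics. Let $G$ be a positive definite $N\times N$ matrix with $\det G=1$, and put
\begin{equation*}
B_{G}=\frac{e_{p}^{*}G^{-1}e_{p}}{(1+|z|^{2})^{p}} .
\end{equation*}
We apply Section \ref{ssflag} twice.
\begin{itemize}
\item On $\C^{r}$ we take the standard metric and the curve $z^{q}e_{q}(-1/z)$. This splits $S$ into lines $L_{1},\dots,L_{r}$ and defines densities $\sigma_{1},\dots,\sigma_{r-1}$. Since $e_{q}(w)^{T}z^{q}e_{q}(-1/z)=(z-w)^{q}$, the osculating hyperplane at $z$ is $\{v:e_{q}(z)^{T}v=0\}$. So $L_{r}$ is spanned by $\overline{e_{q}}$.
\item On $\C^{N}$ we take the metric $G$ and the curve $G^{-1}e_{p}$. This splits $Q$ into lines which we number $L_{r+1},\dots,L_{s}$, and defines densities which we number $\sigma_{r+1},\dots,\sigma_{s-1}$. The $G$-orthogonal complement of $L_{r+1}$ is the kernel of $e_{p}^{*}$.
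\end{itemize}
Thus $b_{g}$ maps $L_{r+1}$ into $L_{r}$ and vanishes on $L_{k}$ for $k>r+1$. For these metrics, $\pi^{-1}|b_{g}|^{2}dA=g^{2}B_{G}\,d\omega$. Finally, set
\begin{equation*}
c_{k}=k(r-k)\quad(1\leq k<r),\qquad c_{k}=(k-r)(s-k)\quad(r<k<s).
\end{equation*}

\begin{theorem}\label{thtoda}
Let $g$ be smooth and positive, and let $G$ be as above. Let $f_{1},\dots,f_{s}$ be smooth real functions of mean zero, and put $u_{k}=f_{k}-f_{k+1}$ for $1\leq k<s$. Then
\begin{equation}\label{toda}
\begin{split}
2\log T(g)\leq{}&\sum_{k=1}^{s}D(f_{k})+d_{r}\log\int g^{2}B_{G}e^{u_{r}}\\
&+\sum_{k\neq r}\Big(d_{k}\log\int\sigma_{k}e^{u_{k}}-c_{k}\int\sigma_{k}u_{k}\Big).
\end{split}
\end{equation}
Here $\sigma_{k}=1$ for $k<r$. If $G=I$, then also $B_{G}=1$ and $\sigma_{k}=1$ for $k>r$.
\end{theorem}

\begin{proof}
Let $t_{1},\dots,t_{s}\in\R$ and $\tau_{k}=t_{k}-t_{k+1}$. Let $H$ be the metric on $S\oplus Q$ for which the lines $L_{k}$ are orthogonal and which on $L_{k}$ is $e^{f_{k}+t_{k}}$ times the metric chosen above. Then $b_{H}=b_{g}$. Replacing the standard metric of $\C^{N}$ by $G$ changes $M_{Q}$ by $r\log\det G=0$. So \eqref{Mflag} gives
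\begin{equation*}
\begin{split}
\mathcal{A}_{g}(H)={}&\sum_{k=1}^{s}D(f_{k})-N\sum_{k\leq r}t_{k}+r\sum_{k>r}t_{k}+e^{\tau_{r}}\int g^{2}B_{G}e^{u_{r}}\\
&+\sum_{k\neq r}c_{k}\int\sigma_{k}\big(e^{\tau_{k}+u_{k}}-1-\tau_{k}-u_{k}\big).
\end{split}
\end{equation*}
We have $Nk+c_{k}=d_{k}$ for $k<r$ and $r(s-k)+c_{k}=d_{k}$ for $k>r$. Summation by parts shows that the terms linear in the $t_{k}$ add up to $-\sum_{k}d_{k}\tau_{k}$. We now minimize over the $\tau_{k}$, using
\begin{equation*}
\min_{\tau}(\mu e^{\tau}-d\tau)=d\log\mu+d-d\log d .
\end{equation*}
The result is
\begin{equation}\label{mintau}
W(g)\leq\min_{\tau}\mathcal{A}_{g}(H)=\big(\text{right side of \eqref{toda}}\big)+C_{0},
\end{equation}
where $C_{0}$ depends only on $N$ and $r$. By Lemma \ref{lmW}, it remains to show that $W(1)=C_{0}$.

Take $g=1$ and $G=I$. The group $SU(2)$ acts on each $\cO(k)$ and preserves its standard metric. Let it act unitarily on $\C^{N}$ and $\C^{r}$ so that $e_{p}$ and $(1+|z|^{2})^{-q}\overline{e_{q}}$ are invariant sections of $\cO(p)\otimes\C^{N}$ and $\cO(-q)\otimes\C^{r}$. Then the lines $L_{k}$ are invariant, which proves the assertions about $\sigma_{k}$. The form $b_{1}d\bar z$ is also invariant, so $SU(2)$ acts holomorphically on $E_{1}$.

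Since $E_{1}$ is trivial, an invariant inner product on its space of holomorphic sections defines an invariant flat metric $H_{*}$. The homogeneous line bundles $L_{k}$ have distinct degrees $2k-1-s$, so the stabilizer of a point acts on their fibers by distinct characters. Hence they are orthogonal for $H_{*}$. By invariance, $H_{*}$ is a constant multiple of the standard metric on each of them. Thus $H_{*}$ is one of the test metrics with all $f_{k}=0$. As $H_{*}$ minimizes $\mathcal{A}_{1}$, equality holds in \eqref{mintau} for this choice, and $W(1)=C_{0}$.
\end{proof}

\section{Proof of Theorem \ref{thmain}: case $p=q$}

The two lemmas of this section hold for all $p\geq q$. They concern the part of \eqref{toda} that comes from $S$. For a density $\nu$, define
\begin{equation}\label{calT}
\mathcal{T}(\nu)=\inf\Big\{\sum_{k=1}^{r}D(f_{k})+\sum_{k=1}^{r-1}d_{k}\log\int e^{f_{k}-f_{k+1}}+d_{r}\int\nu f_{r}\Big\},
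\end{equation}
where $f_{1},\dots,f_{r}\in H^{1}(\Sp)$ have mean zero. The logarithms are nonnegative by Jensen's inequality, and they are weakly continuous on $H^{1}$. So the infimum is attained. A minimizer is smooth by elliptic regularity.

For $1\leq k\leq r$, we also set
\begin{equation*}
m_{k}=\min\Big\{\sum_{j=1}^{k}(h_{j}-h_{j-1})^{2}+\sum_{j=1}^{k-1}\frac{4h_{j}^{2}}{d_{j}}:\ h_{j}\in\R,\ h_{0}=0,\ h_{k}=1\Big\}.
\end{equation*}

\begin{lemma}\label{lmT}
If $\nu$ is centered, then $\mathcal{T}(\nu)\leq-d_{r}^{2}m_{r}\|\nu-1\|^{2}$.
\end{lemma}

\begin{proof}
Take a minimizer in \eqref{calT}. For $1\leq k<r$, let $\nu_{k}$ be the density proportional to $e^{f_{k}-f_{k+1}}$, and let $\nu_{r}=\nu$. Put $\eta_{k}=d_{k}(\nu_{k}-1)$ and $\eta_{0}=0$. The Euler-Lagrange equations are $\Delta f_{k}=\eta_{k}-\eta_{k-1}$. Moreover,
\begin{equation*}
d_{k}\log\int e^{f_{k}-f_{k+1}}=\int\eta_{k}(f_{k}-f_{k+1})-d_{k}\Ent(\nu_{k}).
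\end{equation*}
Summing by parts, we find
\begin{equation*}
-\mathcal{T}(\nu)=\sum_{k=1}^{r}\|\eta_{k}-\eta_{k-1}\|^{2}+\sum_{k=1}^{r-1}d_{k}\Ent(\nu_{k}).
\end{equation*}
Apply Lemma \ref{lmGM} and \eqref{logell} to each $\nu_{k}$ with $k<r$. We obtain functions $y_{k}=\ell_{k}^{-2}-1$, $\ell_{k}\in\mathcal{L}$, such that $-\mathcal{T}(\nu)\geq(I)+(II)$, where
\begin{align*}
(I)&=\sum_{k=1}^{r}\|\eta_{k}-\eta_{k-1}\|^{2}+\sum_{k=1}^{r-1}\frac{4}{d_{k}}\|\eta_{k}\|^{2},\\
(II)&=\sum_{k=1}^{r-1}\big(2d_{k}\|y_{k}\|^{2}-4\langle\eta_{k},y_{k}\rangle\big).
\end{align*}
The densities $\nu_{k}$ need not be centered, so $(II)$ may be negative. We show that $(I)$ compensates for this.

Consider the difference operator
\begin{equation*}
(\mathcal{D}h)_{k}=\Big(2+\frac{4}{d_{k}}\Big)h_{k}-h_{k-1}-h_{k+1},\qquad1\leq k\leq r-1 .
\end{equation*}
Let $h$ solve $\mathcal{D}h=0$ with $h_{0}=0$ and $h_{r}=d_{r}$. Then $h/d_{r}$ is the minimizer for $m_{r}$. Since $2d_{k}-d_{k-1}-d_{k+1}=2$, the sequence $w_{k}=d_{k}-h_{k}$ satisfies
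\begin{equation*}
\mathcal{D}w=6,\qquad w_{0}=w_{r}=0 .
\end{equation*}
By the discrete maximum principle, $h_{k}\geq0$ and $w_{k}>0$ for $1\leq k<r$.

Write $\eta_{k}=h_{k}(\nu-1)+\theta_{k}$, so that $\theta_{0}=\theta_{r}=0$. The mixed terms in $(I)$ vanish because $\mathcal{D}h=0$. For $1\leq k\leq r-2$ we have
\begin{equation*}
2\langle\theta_{k},\theta_{k+1}\rangle\leq\frac{w_{k+1}}{w_{k}}\|\theta_{k}\|^{2}+\frac{w_{k}}{w_{k+1}}\|\theta_{k+1}\|^{2}.
\end{equation*}
Therefore
\begin{equation}\label{estI}
(I)-d_{r}^{2}m_{r}\|\nu-1\|^{2}=\sum_{k=1}^{r-1}\langle(\mathcal{D}\theta)_{k},\theta_{k}\rangle\geq\sum_{k=1}^{r-1}\frac{6}{w_{k}}\|\theta_{k}\|^{2}.
\end{equation}
On the other hand, $2\langle\nu-1,y_{k}\rangle\leq\|y_{k}\|^{2}$ by \eqref{logell}, since $\nu$ is centered. As $h_{k}\geq0$, this gives
\begin{equation}\label{estII}
(II)\geq\sum_{k=1}^{r-1}\big(2w_{k}\|y_{k}\|^{2}-4\langle\theta_{k},y_{k}\rangle\big)\geq-\sum_{k=1}^{r-1}\frac{2}{w_{k}}\|\theta_{k}\|^{2}.
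\end{equation}
Adding \eqref{estI} and \eqref{estII} proves the lemma.
\end{proof}

\begin{lemma}\label{lmm}
If $N>r$, then $d_{r}m_{r}\geq s-1$. If $N=r$, then $d_{r}m_{r}>s-2$.
\end{lemma}

\begin{proof}
We have $m_{1}=1$, so $d_{1}m_{1}=s-1$. This settles the case $r=1$. Minimizing over $h_{k}$ last, we get
\begin{equation*}
m_{k+1}=\min_{t}\big(a_{k}t^{2}+(1-t)^{2}\big)=\frac{a_{k}}{1+a_{k}},\qquad a_{k}=m_{k}+\frac{4}{d_{k}} .
\end{equation*}
Hence $d_{k}m_{k}\geq s-1$ implies
\begin{equation}\label{riccati}
m_{k+1}\geq\frac{s+3}{d_{k}+s+3}.
\end{equation}
Since
\begin{equation*}
(s+3)d_{k+1}-(s-1)(d_{k}+s+3)=2k(s-2k-3),
\end{equation*}
the inequality $d_{k}m_{k}\geq s-1$ passes from $k$ to $k+1$ as long as $2k+3\leq s$.

If $N>r$, then $s\geq2r+1$, and the induction reaches the index $r$. If $N=r\geq2$, it reaches the index $r-1$. Then \eqref{riccati} gives
\begin{equation*}
d_{r}m_{r}\geq\frac{r^{2}(2r+3)}{r^{2}+2r+2}>2r-2=s-2 .\qedhere
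\end{equation*}
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmain} for $p=q$.}
Let $\nu$ be centered, and let $f_{1},\dots,f_{r}$ be a minimizer in \eqref{calT}. Here $s=2r$. In Theorem \ref{thtoda} we choose
\begin{equation*}
G=I,\qquad f_{s+1-k}=-f_{k}\quad(1\leq k\leq r),\qquad g=\nu^{1/2}e^{-f_{r}} .
\end{equation*}
Then $u_{s-k}=u_{k}$ and $g^{2}e^{u_{r}}=\nu$. By \eqref{Lambda} and \eqref{toda},
\begin{equation*}
2d_{r}\Lambda(\nu)\leq2\log T(g)-2d_{r}\int\nu\log g\leq2\mathcal{T}(\nu)-d_{r}\Ent(\nu).
\end{equation*}
Lemmas \ref{lmT} and \ref{lmGM} now yield
\begin{equation*}
\Lambda(\nu)\leq-(d_{r}m_{r}+2)\|\nu-1\|^{2}.
\end{equation*}
By Lemma \ref{lmm}, $d_{r}m_{r}+2>s$. This proves \eqref{dual}, including the assertion about equality. Lemma \ref{lmreduce} gives Theorem \ref{thmain} for $p=q$, which is Corollary \ref{coszego}.\qed

\section{Proof of Theorem \ref{thmain}: case $p\neq q$}

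Now $N>r$. On the bundle $Q$ of larger rank we use a single function $f$, and we adapt the matrix $G$ to $\nu$.

\begin{lemma}\label{lmoneside}
For all $p\geq q$, every density $\nu$, and every positive definite $G$ with $\det G=1$,
\begin{equation}\label{oneside}
2\Lambda_{p,q}(\nu)\leq\frac{1}{d_{r}}\mathcal{T}(\nu)-r\|\nu-1\|^{2}+\int\nu\log B_{G}-\Ent(\nu).
\end{equation}
\end{lemma}

\begin{proof}
Let $f_{1},\dots,f_{r}$ be a minimizer in \eqref{calT}. Let $f$ be the solution of mean zero of $-\Delta f=r(\nu-1)$. In Theorem \ref{thtoda} we choose
\begin{equation}\label{choice}
f_{r+1}=\dots=f_{s}=f,\qquad g^{2}=\frac{\nu\,e^{f-f_{r}}}{B_{G}} .
\end{equation}
Then $u_{k}=0$ for $k>r$, and $g^{2}B_{G}e^{u_{r}}=\nu$. So \eqref{toda} gives
\begin{equation*}
\begin{split}
2\log T(g)-2d_{r}\int\nu\log g\leq{}&\mathcal{T}(\nu)+ND(f)-d_{r}\int\nu f\\
&+d_{r}\Big(\int\nu\log B_{G}-\Ent(\nu)\Big).
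\end{split}
\end{equation*}
The left side is at least $2d_{r}\Lambda_{p,q}(\nu)$. On the right side, $ND(f)-d_{r}\int\nu f=-rd_{r}\|\nu-1\|^{2}$.
\end{proof}

The next lemma is the dual form of Theorem \ref{thberman}. We deduce it from Lemma \ref{lmoneside}.

\begin{lemma}\label{lmbalance}
For every density $\nu$ there is a positive definite $G$ with $\det G=1$ such that
\begin{equation*}
\int\nu\log B_{G}-\Ent(\nu)\leq-(N+1)\|\nu-1\|^{2}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\mu$ be the largest eigenvalue of $G^{-1}$ and $v$ a corresponding unit eigenvector. Then $B_{G}\geq\mu|v^{*}e_{p}|^{2}(1+|z|^{2})^{-p}$. Factoring $v^{*}e_{p}$ into linear factors shows that $\log\big(|v^{*}e_{p}|^{2}(1+|z|^{2})^{-p}\big)$ is bounded in $L^{1}(\Sp)$, uniformly for $|v|=1$. Hence $\int\nu\log B_{G}\geq\log\mu-C$, and $\int\nu\log B_{G}$ attains its minimum under the constraint $\det G=1$.

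Let $G$ be a minimizer and $g_{0}=\nu/B_{G}$. The Lagrange condition is
\begin{equation*}
N\int g_{0}\,\frac{e_{p}e_{p}^{*}}{(1+|z|^{2})^{p}}=G ,
\end{equation*}
where the multiplier is found by taking the trace against $G^{-1}$. The entries of $\sqrt{N}(1+|z|^{2})^{-p/2}e_{p}$ form an orthonormal basis of $V_{p,0}$, so $G$ is its Gram matrix with weight $g_{0}$. For the pair $(p,0)$ we therefore have $T_{p,0}(g_{0})=\det G=1$ and $\nu[g_{0}]=g_{0}B_{G}=\nu$. By \eqref{attain},
\begin{equation*}
\Lambda_{p,0}(\nu)=\int\nu\log B_{G}-\Ent(\nu).
\end{equation*}
For this pair, $r=1$, $d_{r}=N$ and $\mathcal{T}(\nu)=-N^{2}\|\nu-1\|^{2}$ by \eqref{young}. So \eqref{oneside} becomes
\begin{equation*}
2\Lambda_{p,0}(\nu)\leq-(N+1)\|\nu-1\|^{2}+\Lambda_{p,0}(\nu),
\end{equation*}
and the lemma follows.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmain} for $p>q$.}
Let $\nu$ be centered, and let $G$ be given by Lemma \ref{lmbalance}. Combining Lemmas \ref{lmoneside}, \ref{lmT}, \ref{lmbalance} and \ref{lmm}, we get
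\begin{equation*}
2\Lambda(\nu)\leq-(d_{r}m_{r}+r+N+1)\|\nu-1\|^{2}\leq-2s\|\nu-1\|^{2}.
\end{equation*}
This is the inequality in \eqref{dual}.

Suppose that equality holds. Then it holds in \eqref{toda} for the choice \eqref{choice}. So $(f_{1},\dots,f_{s})$ minimizes the right side of \eqref{toda} with $g$ and $G$ fixed. For $r<k<s$, we vary $f_{k+1},\dots,f_{s}$ by the same function of mean zero. Among the $u_{j}$ this changes only $u_{k}$, and we obtain
\begin{equation*}
-(s-k)\Delta f=(d_{k}-c_{k})(\sigma_{k}-1)=r(s-k)(\sigma_{k}-1).
\end{equation*}
Since $-\Delta f=r(\nu-1)$, it follows that $\sigma_{k}=\nu$ for all $r<k<s$.

As $N\geq2$, we may apply \eqref{plucker} to the flag in $\C^{N}$. It gives $\Delta\log\nu=2-2\nu$. This says that $\nu$ times the round metric has Gauss curvature one, so $\nu=\ell^{-2}$ for some $\ell\in\mathcal{L}$. By \eqref{logell}, $\int\nu\log\ell=-\|\nu-1\|^{2}$. Since $\nu$ is centered, $\nu=1$. Thus \eqref{dual} holds, and Lemma \ref{lmreduce} finishes the proof of Theorem \ref{thmain}.\qed

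\section{Proof of Theorem \ref{thplane}}

By scaling we may take $B=2$. Let $\zeta=x_{1}+ix_{2}$ and $q=r-1$. The range of $\Pi$ is the closed span of the functions $\zeta^{j}\bar\zeta^{k}e^{-|\zeta|^{2}/2}$ with $j\geq0$ and $0\leq k\leq q$. Its kernel satisfies (see \cite{hh})
\begin{equation}\label{laguerre}
|\Pi(\zeta,\zeta')|=\frac1\pi\big|L_{q}^{(1)}(|\zeta-\zeta'|^{2})\big|e^{-|\zeta-\zeta'|^{2}/2},\qquad\Pi(\zeta,\zeta)=\frac{r}{\pi},
\end{equation}
where $L_{q}^{(1)}$ is the Laguerre polynomial.

The substitution $z=\zeta/\sqrt{p}$ identifies $L^{2}(\Sp)$ unitarily with $L^{2}(\R^{2})$. It turns $P_{p,q}$ into the projection $\Pi_{p}$ onto the span of
\begin{equation*}
\zeta^{j}\bar\zeta^{k}\Big(1+\frac{|\zeta|^{2}}{p}\Big)^{-(p+q+2)/2},\qquad0\leq j\leq p,\quad0\leq k\leq q .
\end{equation*}
For fixed $j$ and $k$, these functions converge in $L^{2}$ to $\zeta^{j}\bar\zeta^{k}e^{-|\zeta|^{2}/2}$ as $p\to\infty$. Hence $\Pi_{p}\Pi\to\Pi$ strongly. By rotation invariance the kernel of $P_{p,q}$ is constant on the diagonal, so
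\begin{equation*}
\Pi_{p}(\zeta,\zeta)=\frac{(p+1)r}{\pi p}\Big(1+\frac{|\zeta|^{2}}{p}\Big)^{-2}\longrightarrow\frac{r}{\pi}
\end{equation*}
locally uniformly.

Let $\chi$ be the characteristic function of a disc containing the support of $u$. Since $\Pi\chi$ is a Hilbert-Schmidt operator, $\Pi_{p}\Pi\chi\to\Pi\chi$ in the Hilbert-Schmidt norm. Consequently,
\begin{equation*}
\|(\Pi_{p}-\Pi)\chi\|_{HS}^{2}=\tr(\chi\Pi_{p}\chi)+\tr(\chi\Pi\chi)-2\operatorname{Re}\tr(\chi\Pi_{p}\Pi\chi).
\end{equation*}
To see that this tends to zero, first let $\Pi'\leq\Pi$ be the projection onto the span of finitely many of the functions $\zeta^{j}\bar\zeta^{k}e^{-|\zeta|^{2}/2}$. Let $\Pi_{p}'\leq\Pi_{p}$ be the projection onto the span of their approximations above. Then $\Pi_{p}'\to\Pi'$ in trace norm. The positive operators $\chi(\Pi_{p}-\Pi_{p}')\chi$ have traces converging to $\tr\big(\chi(\Pi-\Pi')\chi\big)$, and this number can be made arbitrarily small by the choice of $\Pi'$. It follows that $(\Pi_{p}-\Pi)\chi\to0$ in the Hilbert-Schmidt norm, and that $\chi\Pi_{p}\chi\to\chi\Pi\chi$ in trace norm.

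Put $u_{p}(z)=u(\sqrt{p}\,z)$. We have shown that
\begin{equation*}
T_{p,q}(e^{u_{p}})=\det\big(I+(e^{u}-1)\chi\Pi_{p}\chi\big)\longrightarrow\det\big(I+\Pi(e^{u}-1)\Pi\big).
\end{equation*}
Moreover,
\begin{equation*}
d_{r}\int u_{p}\longrightarrow\frac{r}{\pi}\int_{\R^{2}}u\,dx,\qquad\frac{d_{r}}{s}D(u_{p})=\frac{(p+1)r}{p+1+r}\cdot\frac{1}{8\pi}\int_{\R^{2}}|\nabla u|^{2}dx .
\end{equation*}
The inequality now follows from Theorem \ref{thmain} by letting $p\to\infty$.

Finally, suppose that the inequality holds with a constant $C$ in place of $\frac{r}{8\pi}$. Replace $u$ by $tu$ and compare the terms of order $t^{2}$ as $t\to0$. This gives
\begin{equation*}
\frac14\int_{\R^{2}}\int_{\R^{2}}|\Pi(x,x')|^{2}|u(x)-u(x')|^{2}dx\,dx'\leq C\int_{\R^{2}}|\nabla u|^{2}dx .
\end{equation*}
Now replace $u$ by $u(\cdot/R)$ and let $R\to\infty$. The right side does not change. By \eqref{laguerre} and dominated convergence, the left side tends to
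\begin{equation*}
\frac{1}{8\pi}\int_{0}^{\infty}tL_{q}^{(1)}(t)^{2}e^{-t}dt\int_{\R^{2}}|\nabla u|^{2}dx=\frac{r}{8\pi}\int_{\R^{2}}|\nabla u|^{2}dx .
\end{equation*}
Hence $C\geq\frac{r}{8\pi}$, and Theorem \ref{thplane} is proved.\qed

\end{document}
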